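\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{I\!H}
\newcommand{\cd}{\check\delta}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The Hodge package on Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Laplacian on differential forms of a compact Alexandrov space without boundary has compact resolvent, and that its kernel is an intersection cohomology group. Lott obtained these conclusions under a local bi-Lipschitz hypothesis, which we remove. We also bound the positive eigenvalues from both sides in terms of the dimension, the diameter, the volume and a lower curvature bound. For Riemannian manifolds this proves Lott's conjecture that, under a lower sectional curvature bound, small eigenvalues on forms require collapse. The proof is an induction over tangent cones which reduces the analysis near each singularity to a model problem on a half-space.
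\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $n$. Let $\Delta_k$ be its Laplacian on $k$-forms, with positive eigenvalues $\lambda_{k,1}\le\lambda_{k,2}\le\cdots$. We use the name \emph{Hodge package} for four facts:
\begin{enumerate}
\item $\Delta_k$ has compact resolvent;
\item its kernel is a topologically defined cohomology group;
\item $\lambda_{k,j}$ is comparable to $j^{2/n}$;
\item the comparison is uniform over compact families of metrics.
\end{enumerate}

\emph{We establish this package for Alexandrov spaces with curvature bounded below, where compactness in \textup{(4)} refers to noncollapsed Gromov--Hausdorff convergence.}

For functions, the Laplacian of an Alexandrov space was constructed by Kuwae, Machigashira and Shioya \cite{KMS}, who proved that its spectrum is discrete. Forms are harder for two reasons. The Bochner formula in general degree involves the curvature operator, which a lower sectional curvature bound does not control. Moreover, the homeomorphisms given by Perelman's stability theorem \cite{Pe,Ka} do not act on $L^2$ forms.

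Lott \cite{Lo2} constructed a Laplacian on forms for Alexandrov spaces. He proved (1) and (2) for spaces which are locally bi-Lipschitz to iterated cones, extending Cheeger's theory \cite{Ch}. That hypothesis would follow from a bi-Lipschitz stability theorem announced by Perelman, of which, as far as we know, no proof has appeared.

Item (4) is already a problem for smooth manifolds. Colbois and Courtois \cite{CC} bounded $\lambda_{k,1}$ from below in terms of diameter, volume and a two-sided sectional curvature bound. Lott \cite{Lo1} conjectured that the upper curvature bound is unnecessary, and later proved upper bounds for the eigenvalues \cite{Lo2}. More recent lower bounds include that of Honda and Mondino \cite{HM}, for one-forms in dimension four with bounded Ricci curvature, and that of Bhattacharya, Maity and Tiwari \cite{BMT}, who assume lower bounds on Ricci curvature and injectivity radius.

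Here are our results. The Laplacian is that of the maximal $L^2$ de Rham complex, and $\IH^*$ is real intersection cohomology of upper middle perversity; see \S2.

\begin{theorem}\label{A}
Let $X$ be a compact finite-dimensional Alexandrov space without boundary. For every $k$:
\begin{itemize}
\item[1)] $\Delta_k$ has compact resolvent;
\item[2)] $\ker\Delta_k\cong H^k_{(2)}(X)\cong \IH^k(X)$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{B}
Given $n$, $D$ and $v_0>0$, there is a constant $C$ with the following property. If $X$ is as above, with dimension $n$, curvature $\ge-1$, diameter $\le D$ and volume $\ge v_0$, then
\[
C^{-1}j^{2/n}\le\lambda_{k,j}(X)\le Cj^{2/n}\qquad(0\le k\le n,\ j\ge1).
\]
\end{theorem}

\begin{corollary}[Lott's conjecture]\label{C}
On a closed connected Riemannian $n$-manifold with sectional curvature $\ge-1$, diameter $\le D$ and volume $\ge v_0$, every positive eigenvalue of the Hodge Laplacian is at least $c(n,D,v_0)>0$.
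\end{corollary}

We assume neither orientability nor the Witt condition. The constants come from compactness arguments and are not effective. We do not prove bi-Lipschitz stability.

The strategy comes from the work of Albin, Leichtnam, Mazzeo and Piazza on Witt spaces \cite{ALMP}. They argue by induction on depth. Near a stratum they pass to the model $\R^m\times C(\Sigma)$, on whose link $\Sigma$ the analysis is already known. After a rescaling, the delicate part of the model comes only from the cohomology of $\Sigma$. It is a problem on the half-space $\R^m\times\R^+$, with exponents determined by the distance of the cohomological degree from $\frac12\dim\Sigma$.

An Alexandrov space has no resolution by a manifold with corners, and its singular points may be dense. We therefore change the scheme in three ways.
\begin{itemize}
\item Depth is replaced by a partial order on tangent cones. We study a maximal cone near which the theorem fails.
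\item Edge coordinates are replaced by a Lipschitz map to a half-space, together with a variable scale below which the inductive hypothesis applies. This is modelled on the neck regions of Cheeger, Jiang and Naber \cite{CJN}; see also Li and Naber \cite{LN}.
\item The reduction to the half-space is made in a \v Cech--de Rham complex, following Weil \cite{We} and Whitney \cite{Wh}. Perelman's homeomorphisms are applied only to cohomology classes, never to forms.
\end{itemize}
The model problem is then solved by Cheeger's two radial homotopies \cite{Ch}. We return from forms to cochains by averaging over a family of maps, in the spirit of the Hilsum--Skandalis replacement \cite{HiS} used in \cite{ALMP}.

The paper has three parts. Sections 2 and 3 collect the background and set up the induction. Sections 4 to 6 carry out the inductive step. Section 7 deduces the spectral results.

\section{Alexandrov spaces, $L^2$ forms and intersection cohomology}

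\subsection{Alexandrov spaces}
Fix $n\ge2$; the case of a circle is elementary. Unless stated otherwise, Alexandrov spaces are complete, $n$-dimensional and without boundary. We write $|yy'|$ for distance, and $r^{-1}X$ for $X$ with distances divided by $r$. Let $\cM$ be the space of pointed Alexandrov spaces of curvature $\ge-1$, with a fixed metric inducing pointed Gromov--Hausdorff convergence. Besides the comparison and splitting theorems, we use the following facts.

\begin{itemize}
\item[(A1)] \cite{BGP,Ka} The function $\operatorname{vol}B(x,1)$ is continuous on $\cM$, and the sets where it is $\ge v_0>0$ are compact. In particular $\cM$ is locally compact. As $r\to0$, $(r^{-1}X,x)$ converges to the tangent cone $T_xX$, which is $\R^n$ for almost every $x$.

\item[(A2)] \cite{BGP,OS} For a small dimensional constant $\delta_n$, the set $X^*$ of $(n,\delta_n)$-strained points is open and of full measure. It is a Lipschitz manifold with a measurable Riemannian metric. There is $r_n>0$ such that, for $(X,x)$ near $(\R^n,0)$, the ball $B(x,r_n)$ lies in $X^*$ and has a $2$-bi-Lipschitz open embedding in $\R^n$.

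\item[(A3)] (Stability, \cite{Pe,Ka}.) Let $(X_i,x_i)\to(X,x)$ in $\cM$, and let $R>1$. For large $i$ there are open embeddings $\phi_i:B(x,R)\to X_i$ whose images contain $B(x_i,R-1)$, and whose distance from the Gromov--Hausdorff approximations tends to zero. If $X$ is compact, there are such homeomorphisms $X\to X_i$.
\end{itemize}
We call $(\phi_i)$, or its restriction to an open set, an \emph{approximating sequence}.

\subsection{The $L^2$ complex}
For $U\subset X$ open, let $\Omega_X(U)$ be the space of forms $\omega$ on $U\cap X^*$ such that $\omega$ and $d\omega$ are square integrable over every compact subset of $U$. Here $d$ is the distributional differential on $X^*$. These sheaves are modules over the locally Lipschitz functions, so they are soft. Norms of forms are $L^2$ norms. In degree zero, an equation $\omega=d\beta$ means $\omega=0$.

For compact $X$, the global sections form a Hilbert complex, with cohomology $H^*_{(2)}(X)$ and self-adjoint Laplacian $\Delta=dd^*+d^*d$. The set $X\setminus X^*$ has zero capacity \cite{KMS}. So one obtains the same $d$ by testing against Lipschitz forms on all of $X$, as in \cite{Lo2}.

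We shall patch forms as follows. Let $T$ be a simplicial complex with ordered vertices. Attach to each simplex $\sigma$ an open set $U_\sigma\subset X$, with $U_\sigma\subset U_{\sigma'}$ when $\sigma'$ is a face of $\sigma$. Families $\xi=(\xi_\sigma)$ with $\xi_\sigma\in\Omega_X(U_\sigma)$ form a double complex. We call $l=\dim\sigma$ the \emph{level}. The total differential is $\DD=\cd+(-1)^ld$, where $\cd$ is the simplicial coboundary.

Let $(\chi_v)$ be a locally finite Lipschitz partition of unity on an open set $W$, indexed by the vertices. Assume that at each point the vertices with $\chi_v>0$ span a simplex. Assume also that the closure in $W$ of $\bigcap_{v\in\sigma}\{\chi_v>0\}$ lies in $U_\sigma$. For $\sigma=(v_0,\dots,v_l)$ put
\begin{equation}\label{whitney}
w_\sigma=l!\sum_i(-1)^i\chi_{v_i}\,d\chi_{v_0}\wedge\cdots\widehat{d\chi_{v_i}}\cdots\wedge d\chi_{v_l},
\qquad \cI\xi=\sum_\sigma w_\sigma\wedge\xi_\sigma .
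\end{equation}
Whitney's identity $dw_\sigma=\sum_\tau[\tau:\sigma]w_\tau$ gives $d\cI=\cI\DD$. If $\xi$ is the level zero family of restrictions of a form $\omega$, then $\cI\xi=\omega$.

\subsection{Intersection cohomology}
An Alexandrov space is a CS set in the sense of Siebenmann \cite{Fu}, with no strata of codimension one since the boundary is empty. We use its intrinsic stratification \cite{Ki}, which open embeddings preserve. Put $p(c)=\lfloor(c-1)/2\rfloor$. For a real vector space $V$, regarded as a constant sheaf on the top stratum, Deligne's complex is
\[
\IC(V)=\tau_{\le p(n)}Rj_{n*}\cdots\tau_{\le p(2)}Rj_{2*}V ,
\]
where $j_c$ adjoins the strata of codimension $c$. Write $\IC=\IC(\R)$. Let $\IH^*(Q)$ be its hypercohomology on a subset $Q$, and $\IH^*_y$ its stalk cohomology. The following facts are standard \cite{GM,HaS}.

\begin{itemize}
\item[(I1)] $\IC$ is constructible and may be computed from any CS stratification without strata of codimension one. Since links are compact, $\IC(V)=\IC\otimes V$. Restriction in $\IH^*$ from an open set to a compact subset has finite rank.

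\item[(I2)] (Cone formula.) Let $K=\R^m\times C(\Sigma)$ be an Alexandrov cone with $f=\dim\Sigma\ge1$. Write its points as $(u,z)$, with $|z|$ the distance from $z$ to the vertex, and let $S=\{|z|=0\}$. A \emph{shell} is a set $O\times\{a<|z|<b\}$, with $O$ a ball in $\R^m$ and $0<a<b$. The space
\[
E^*=\IH^*(K\setminus S)
\]
is finite-dimensional and restricts isomorphically to every shell. The sets $O\times\{|z|<b\}$, and balls centred on $S$, have no cohomology in degrees $>f/2$. In degrees $\le f/2$ their cohomology restricts isomorphically to any shell they contain. The same holds for the closures of these sets.
\end{itemize}

Isotopic open embeddings induce the same map on $\IH^*$. Siebenmann's deformation theorem \cite{Si} says that an open embedding close to the inclusion is isotopic to one which equals the inclusion on a given compact set. Hence:
\begin{itemize}
\item[(I3)] Let $U'\Subset U$ be open subsets of a CS set $Y$. An open embedding $U\to Y$ sufficiently close to the inclusion induces the same map $\IH^*(Y)\to\IH^*(U')$ as the inclusion.
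\end{itemize}

\begin{lemma}\label{canonical}
Let $\cF$ be a bounded complex of sheaves on an open subset of $X$, with a map $V\to\cF$ which is a quasi-isomorphism over the top stratum. Suppose that $H^k(\cF)_y=0$ whenever $\IH^k_y=0$. Then there is a unique morphism $\cF\to\IC\otimes V$ in the derived category which is the identity of $V$ over the top stratum.
\end{lemma}

\begin{proof}
On the union of the strata of codimension $\le c$, the cohomology sheaves of $\cF$ vanish above degree $p(c)$. So on this open set
\[
\operatorname{Hom}(\cF,\tau_{\le p(c)}Rj_{c*}\cF')=\operatorname{Hom}(\cF,Rj_{c*}\cF')=\operatorname{Hom}(j_c^*\cF,\cF')
\]
for any $\cF'$. Induct on $c$.
\end{proof}

We call this the \emph{canonical morphism}. By uniqueness, it is compatible with restriction to open subsets.

\section{The inductive scheme}

\subsection{Good points}
The inductive hypothesis must contain both the identification with $\IC$ and uniform estimates. We express the latter through sequences. Given an approximating sequence $(\phi_i)$, define a complex of sheaves $\cB$ on its domain. A section over $U$ is a sequence $\omega_i\in\Omega_{X_i}(\phi_iU)$ such that
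\[
\sup_i\big(\|\omega_i\|_{\phi_iQ}+\|d\omega_i\|_{\phi_iQ}\big)<\infty\quad\text{for each compact }Q\subset U .
\]
Distance functions on the $X_i$ provide uniformly Lipschitz cutoffs, so $\cB$ is soft.

\begin{definition}
Consider two conditions on $(X,x)\in\cM$.
\begin{itemize}
\item[(G1)] Near $x$, Lemma \ref{canonical} applies to $\R\to\Omega_X$, and the canonical morphism $\Omega_X\to\IC$ is an isomorphism.
\item[(G2)] Let $(\phi_i)$ be any approximating sequence defined near $x$ whose images consist of points satisfying \textup{(G1)}. Then the map
\[
H^*(\cB)_x\to\textstyle\prod_i\IH^*_x,\qquad(\omega_i)\mapsto(\phi_i^*[\omega_i]),
\]
is injective, and its image is the space of bounded sequences.
\end{itemize}
Let $\cG\subset\cM$ be the interior of the set where both hold. A point $x\in X$ is \emph{good} if $(X,x)\in\cG$.
\end{definition}

\begin{theorem}\label{allgood}
$\cG=\cM$.
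\end{theorem}

The proof ends in \S6. For $r\le1$, both conditions pass from $(r^{-1}X,x)$ to $(X,x)$. Since rescaling is continuous, so does membership of $\cG$. As $\cG$ is open,
\begin{equation}\label{tangent}
T_xX\in\cG\ \Longrightarrow\ (X,x)\in\cG .
\end{equation}
Also $(\R^n,0)\in\cG$. This follows from (A2) and the $L^2$ Poincar\'e lemma, with its estimate, on Euclidean balls \cite{IL}.

\begin{lemma}\label{sequence}
Let $(\phi_i)$ be an approximating sequence defined near a compact set $Q$ of good points. After finitely many terms are discarded, taking classes gives an isomorphism
\[
H^*\Big(\varinjlim_{U\supset Q}\cB(U)\Big)\cong\IH^*(Q)\otimes\ell^\infty\subset\textstyle\prod_i\IH^*(Q).
\]
\end{lemma}

\begin{proof}
Since $\cG$ is open, we may assume that the domain and all the images of the $\phi_i$ consist of good points. By (G2), Lemma \ref{canonical} gives a morphism $\cB\to\IC\otimes\ell^\infty$. By uniqueness, its $i$th component is the composite $\cB\to\phi_i^{-1}\Omega_{X_i}\to\IC$. So it is an isomorphism on stalks, by (G2) again. Finally, $\cB$ is soft, and cohomology on a compact set commutes with direct sums.
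\end{proof}

\subsection{A maximal cone}
Write $(Y,y)\preceq(Y',y')$ if there is a map $Y\to Y'$, not necessarily continuous, which does not decrease distances and preserves the distance to the base point. This relation is transitive, and it is closed, as one sees by taking ultralimits of the maps. It is antisymmetric, because a noncontracting self-map of a compact metric space is a surjective isometry. The volume of the unit ball is monotone for $\preceq$.

Suppose that $X_i$ has curvature $\ge-\kappa_i$, that $r_i\le R_i$, and that $\kappa_iR_i^2\to0$. Move each point along a shortest path towards $y_i$, so that its distance from $y_i$ is multiplied by $r_i/R_i$. By Toponogov's theorem,
\begin{equation}\label{monotone}
\lim(R_i^{-1}X_i,y_i)\preceq\lim(r_i^{-1}X_i,y_i)
\end{equation}
whenever the limits exist.

\emph{Until the end of \S6 we assume that $\cG\ne\cM$.} By \eqref{tangent}, some cone $K_0$, based at its vertex, lies outside $\cG$. The cones $\succeq K_0$ outside $\cG$ form a compact set. By Zorn's lemma, a closed partial order on a compact set has a maximal element. Fix such an element $(K,o)$.

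Split $K=\R^m\times C(\Sigma)$, where $C(\Sigma)$ contains no line. Since $K\neq\R^n$ and $K$ has no boundary,
\[
n=m+1+f,\qquad f=\dim\Sigma\ge1 .
\]
We use the notation of (I2). We have
\begin{equation}\label{spine}
(K,q)\cong(K,o)\iff q\in S .
\end{equation}
Indeed, if $q\ne o$ is also a vertex, then dilating the ray $oq$ about $q$ produces a line through $o$ and $q$.

Call $(X,x)$ \emph{$\delta$-conical} if it has curvature $\ge-\delta$ and its distance from $(K,o)$ in $\cM$ is less than $\delta$. Say that $y$ is $\delta$-conical \emph{at scale $r$} if $(r^{-1}X,y)$ is $\delta$-conical. The next lemma plays the role of a decrease in depth.

\begin{lemma}\label{dichotomy}
For each $\eta\in(0,1)$ there are $\delta>0$ and a compact set $\cK\subset\cG$ with the following property. Let $(X,x)$ be $\delta$-conical, $y\in B(x,1/\eta)$, and $0<r\le r'\le1/\eta$. If $y$ is not $\eta$-conical at scale $r'$, then $(r^{-1}X,y)\in\cK$.
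\end{lemma}

\begin{proof}
For small $\delta$ these rescaled spaces lie in a fixed compact subset of $\cM$, by the Bishop--Gromov inequality. Let $\cK_0$ be the compact set of their limits along sequences with $\delta\to0$. It suffices to prove $\cK_0\subset\cG$, for then any compact neighbourhood of $\cK_0$ in $\cG$ will do.

Let $(Y,y)$ be such a limit. Along a subsequence the spaces at scale $r'$ converge to some $(Y',y')\not\cong(K,o)$. If $R_i\to\infty$ slowly, the spaces at scale $R_i$ converge to $(K,o)$. By \eqref{monotone},
\[
(K,o)\preceq(Y',y')\preceq(Y,y)\preceq T_yY .
\]
If $(Y,y)\notin\cG$, then $T_yY\notin\cG$, and so $T_yY\cong K$ by maximality. Antisymmetry then gives $(Y',y')\cong(K,o)$, a contradiction.
\end{proof}

\subsection{Charts and local estimates}
An \emph{$\eps$-chart of scale $r$ at $y\in X$} is an open embedding $\theta$ of $B(o,1/\eps)\subset K$ in $X$ whose image contains $B(y,r/(2\eps))$ and which satisfies
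\[
|\theta(o)y|\le\eps r,\qquad\big|\,|\theta(q)\theta(q')|-r|qq'|\,\big|\le\eps r .
\]
By (A3), one exists whenever $y$ is $\delta$-conical at scale $r$ with $\delta$ small enough. Put $\lambda_0=2^{4n+8}$, and define subsets of $K$ by
\[
B_\lambda=\{|u|<\lambda,\ |z|<\lambda\},\qquad A_\lambda=\{|u|<\lambda,\ \lambda^{-1}<|z|<\lambda\}.
\]

Similarities of $K$ preserve $S$, by \eqref{spine}, so they act on $E$. Dilations and translations act trivially. By (I3), the compact group of isometries fixing $o$ acts through a finite group. Thus the similarities act through a finite group $\Gamma$. Fix a $\Gamma$-invariant norm on $E$.

Let $\theta,\theta'$ be $\eps$-charts of scales $r,r'$, with $r/10\le r'\le10r$ and with centres at distance at most $10r$. By the Arzel\`a--Ascoli argument, $\theta^{-1}\theta'$ is as close as we wish to a similarity on $B(o,4\lambda_0)$ once $\eps$ is small. By (I3) we obtain:
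\begin{equation}\label{transition}
\theta^{-1}\theta':A_{\lambda_0}\to K\setminus S\ \text{ acts on $E$ by an element of }\Gamma .
\end{equation}
The element is the identity if $\theta^{-1}\theta'$ is within $100\eps$ of the inclusion. In particular, norms of classes are preserved through arbitrarily many changes of scale. From now on $\eps$ is small in terms of $K$ and $\lambda_0$.

Suppose that $\theta$ maps a shell to good points. A closed form defined on the image then has a class $[\omega]\in E$, obtained by pulling back its intersection cohomology class.

\begin{lemma}\label{local}
For every compact $\cK\subset\cG$ there is $C$ with the following property. Let $U_\lambda$ stand for $A_\lambda$ throughout, or for $B_\lambda$ throughout, with $\lambda\in\{4,8,\dots,\lambda_0\}$. Let $\theta$ be an $\eps$-chart of scale $r$ such that $(r^{-1}X,y)\in\cK$ for all $y\in\theta(U_\lambda)$. Let $\omega$ be a closed $L^2$ form of degree $a$ on $\theta(U_\lambda)$.
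\begin{itemize}
\item[i)] $|[\omega]|\le Cr^{a-n/2}\|\omega\|$. If $U_\lambda=B_\lambda$ and $a>f/2$, then $[\omega]=0$.
\item[ii)] If $[\omega]=0$, then $\omega=d\beta$ on $\theta(U_{\lambda/2})$ with $\|\beta\|\le Cr\|\omega\|$.
\item[iii)] If $U_\lambda=A_\lambda$ or $a\le f/2$, each $\alpha\in E^a$ is the class of a closed form on $\theta(U_{\lambda/2})$ of norm at most $Cr^{n/2-a}|\alpha|$.
\end{itemize}
\end{lemma}

\begin{proof}
The vanishing in i) is (I2). For the rest, rescale to $r=1$ and suppose that one of the assertions fails for $(X_i,\theta_i)$ with $C=i$. Normalize the offending forms or classes to have norm one. Along a subsequence, $U_\lambda$ is fixed and $(X_i,\theta_i(o))$ converges to a space $Y$. Take $\phi_i$ as in (A3), on a large ball of $Y$.

The maps $\psi_i=\phi_i^{-1}\theta_i$ restrict to $2\eps$-charts in $Y$. By making them converge on a finite $\eps$-net, we may assume that all of them are within $10\eps$ of one of them, $\psi$. Then $\psi^{-1}\psi_i$ acts as the identity on $E$.

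Put $Q=\psi(\overline{U_{3\lambda/4}})$. This set contains every $\psi_i(U_{\lambda/2})$, and a fixed neighbourhood of it lies in every $\psi_i(U_\lambda)$. Its points are good, since $\cK$ is closed. By (I2), $\IH^*(Q)$ is $E$ or $E^{\le f/2}$. Lemma \ref{sequence} now says three things near $Q$. Bounded sequences of closed forms have bounded classes. If the classes vanish, there are bounded primitives. Bounded sequences of classes have bounded representatives. In each case we have a contradiction.
\end{proof}

\section{Edge coordinates on an almost conical ball}

We construct substitutes $\pi$ and $h$ for the coordinates $u$ and $|z|$. They describe $X$ down to a scale $s(u)$, at which the whole ball over $u$ satisfies the inductive hypothesis. Let $J=[-1,1]^m$, which is a point if $m=0$.

\begin{proposition}\label{neck}
For small $\eps>0$ there are $\delta>0$ and a compact $\cK\subset\cG$ such that every $\delta$-conical $(X,x)$ carries the following data:
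\begin{itemize}
\item $1$-Lipschitz functions $\pi_1,\dots,\pi_m$ and $h\ge0$ on $X$, with $\pi(x)=0$ and $h(x)\le\eps$;
\item an $\eps$-Lipschitz function $s:\R^m\to[0,\infty)$, with $s\le\eps$ on $J$;
\item for each $u\in J$ and $0<r\le2$ with $r\ge s(u)$, an $\eps$-chart $\theta=\theta_{u,r}$ of scale $r$.
\end{itemize}
These charts have the following properties:
\begin{itemize}
\item[a)] $|\pi\theta(u',z)-u-ru'|+\big|h\theta(u',z)-r|z|\big|\le\eps r$;
\item[b)] if $|\pi(y)-u|\le\lambda_0r$ and $h(y)\le\lambda_0r$, then $y$ lies in the image of $\theta$;
\item[c)] $(r^{-1}X,\theta(u',z))\in\cK$ if $|z|\ge\eps$, and also if $r=s(u)$.
\end{itemize}
\end{proposition}

\begin{proof}
We choose small parameters $\tau$, $\eta$, $\delta$, in this order. The letter $\Psi$ denotes any quantity which these choices make as small as we wish, for the given $\eps$. Apart from the distant points in Step 1, all points considered lie in $B(x,3/\tau)$. All scales are at most $\tau^{-2}$. Let $\cK$ be given by Lemma \ref{dichotomy} for $\eta$.

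\emph{Step 1: the map $\pi$.} Choose $a_j,b_j\in X$ corresponding to the points $\pm Re_j$ of $S$, where $R\to\infty$ slowly as $\delta\to0$. Put $\pi_j(y)=|b_jy|-|b_jx|$. As $\delta\to0$, the comparison angles at $y$ between $a_j$ and $b_j$ tend to $180^\circ$, and those between points with different indices tend to $90^\circ$.

Consider any limit of spaces $(r^{-1}X,y)$ along which this happens. By monotonicity of comparison angles, shortest paths from $y$ to $a_j$ and $b_j$ subconverge to $m$ orthogonal lines. The limit of $(\pi_j-\pi_j(y))/r$ is $1$-Lipschitz and equals signed arclength on the $j$th line. By the splitting theorem, it is the corresponding linear coordinate. If the limit space is $K$, the lines span $S$. We may then apply an orthogonal map of $S$, and use (A3).

We conclude that if $y$ is $\Psi$-conical at scale $r$, there is a $\Psi$-chart $\theta$ of scale $r$ at $y$ with
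\begin{equation}\label{adapted}
|\pi\theta(u',z)-\pi(y)-ru'|\le\Psi r .
\end{equation}
If $y$ is even $\eta$-conical at scale $r$, the errors can be made arbitrarily small in terms of $\tau$. We call these charts \emph{adapted}.

\emph{Step 2: the function $s$ and the centres.} For $y\in\overline B(x,1/\tau)$, let $\rho(y)$ be the supremum of the scales $r\le\tau^{-2}$ at which $y$ is not $\eta$-conical, with $\sup\emptyset=0$. Define
\[
s(u)=\tau\inf_y\big(|u-\pi(y)|+\rho(y)\big).
\]
This function is $\tau$-Lipschitz. Let $|u|\le\tau^{-1/2}$. Taking for $y$ a point corresponding to $u\in S$, we see that $s(u)\le\tau$. We claim that there is a point $y(u)$ such that
\begin{equation}\label{centre}
\begin{gathered}
|\pi(y(u))-u|\le\Psi s(u),\\
y(u)\text{ is $\Psi$-conical at all positive scales in }[s(u)/2,\tau^{-2}].
\end{gathered}
\end{equation}
If $s(u)=0$, take a limit point of a minimizing sequence. Otherwise put $r_1=2s(u)/\tau\le2$, and choose $y$ with $|u-\pi(y)|+\rho(y)<r_1$. Take an adapted chart of scale $r_1$ at $y$, and let $y(u)$ be the image of $(u-\pi(y))/r_1\in S$. Since $\eta$ is small in terms of $\tau$, this chart proves the first assertion, and the second for scales up to $r_1/\tau$. At a larger scale $r$, the point $y$ is $\eta$-conical and $|y\,y(u)|\le2\tau r$. This proves \eqref{centre}.

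\emph{Step 3: the centres follow $S$.} Fix a constant $A\ge1$. Suppose that $y$ and $y'$ are $\Psi$-conical at all scales in $[r,\tau^{-2}]$, and that $|\pi(y)-\pi(y')|\le Ar$. Let $\theta$ be an adapted chart of scale $r$ at $y$. We claim that
\begin{equation}\label{follow}
y'\text{ is within $\Psi r$ of the image under $\theta$ of }(\pi(y')-\pi(y))/r\in S .
\end{equation}
Put $r'=\max(r,|yy'|)$. In an adapted chart of scale $r'$ at $y$, the point $y'$ corresponds to some $q\in B(o,2)$, and $(K,q)$ is $\Psi$-close to $(K,o)$. By \eqref{spine} and compactness, $q$ is within $\Psi$ of $S$. So \eqref{adapted} gives $|yy'|\le Ar+\Psi r'$, whence $|yy'|\le2Ar$. The same argument at scale $r$ now gives \eqref{follow}.

In particular, \eqref{follow} applies to $x$ and $y(u)$ with $r=1$. So $|x\,y(u)|\le|u|+\Psi$ for $u\in J$.

\emph{Step 4: conclusion.} Let $h$ be the distance from the set of all the centres $y(u)$. Then $h(x)\le\Psi$. Let $\theta_{u,r}$ be the restriction to $B(o,1/\eps)$ of an adapted chart of scale $r$ at $y(u)$. Take $A$ large in terms of $n$ and $\eps$.

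If $|u_1-u|\le Ar$, then $s(u_1)\le2r$. By \eqref{centre} and \eqref{follow}, $y(u_1)$ is then within $\Psi r$ of the image of $(u_1-u)/r\in S$. If $|u_1-u|>Ar$, then \eqref{centre} gives $|\pi(y(u_1))-\pi(y(u))|\ge Ar/2$, so $y(u_1)$ is far from the image of $\theta_{u,r}$. These two facts and \eqref{adapted} prove a).

Let $y$ be as in b), and choose a centre within $2\lambda_0r$ of $y$. The same two facts place this centre, and hence $y$, within $C(n)\lambda_0r$ of $y(u)$. This proves b).

Finally let $y=\theta_{u,r}(u',z)$, which lies in $B(x,1/\tau)$. If $|z|\ge\eps$, then $y$ is not $\eta$-conical at scale $r$, by \eqref{spine} and compactness. If $r=s(u)$, the definition of $s$ gives
\[
\rho(y)\ge r/\tau-|u-\pi(y)|\ge r/\tau-2r/\eps>r .
\]
In both cases Lemma \ref{dichotomy} gives c).
\end{proof}

\section{The model problem on a half-space}

Let $s$ be as above, and put
\[
r(u,t)=|t|+s(u),\qquad P=\{(u,t)\in J\times[0,1]:r(u,t)>0\}.
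\]
The set $P$ is contractible. Decompose it into maximal dyadic cubes whose size is at most a small fixed multiple of $r$, and subdivide barycentrically. This gives a Whitney triangulation $T$. Write $(u_\sigma,t_\sigma)$ for the barycentre of $\sigma$, and $r_\sigma=r(u_\sigma,t_\sigma)$. Every simplex has diameter at most $r_\sigma/100$, and every top simplex contains a ball of radius $r_\sigma/C$. Let $T_0$ be the subcomplex lying in $\{t=0\}$.

For a real cochain $c$ of degree $l$ and a weight $\mu$, put
\[
|c|_\mu^2=\sum_{\dim\sigma=l}r_\sigma^{\mu+m+1-2l}|c_\sigma|^2 .
\]

\begin{lemma}\label{hardy}
Let $c$ be an $l$-cocycle on $T$. The constants below depend only on $m$ and $\mu$.
\begin{itemize}
\item[i)] If $\mu\ge0$, $l\ge1$ and $|c|_\mu<\infty$, then $c=\cd\gamma$ with $|\gamma|_\mu\le C|c|_\mu$.
\item[ii)] If $l\ge2$ and $c$ is bounded, then $c=\cd\gamma$ with $\sup|\gamma|\le C\sup|c|$.
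\item[iii)] If $\mu\le-1$, $|c|_\mu<\infty$ and $c$ vanishes on $T_0$, then $c=\cd\gamma$, where $\gamma$ vanishes on $T_0$ and $|\gamma|_{\mu-2}\le C|c|_\mu$. For $l=0$ this means $c=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varphi=\sum c_\sigma w_\sigma$ be the Whitney form of $c$, built from barycentric coordinates. It is closed, its coefficients are affine on each simplex, and $\int_\sigma\varphi=c_\sigma$. Also $\int|\varphi|^2r^\mu\le C|c|^2_\mu$. Write $\varphi=\varphi'+dt\wedge\varphi''$, where $\varphi'$ and $\varphi''$ do not involve $dt$. We first find a primitive $\psi$ of $\varphi$.

In cases i) and ii) we integrate from the top. The face $t=1$ consists of boundedly many simplices, of size comparable to $1$. So the closed form $\varphi'(\cdot,1)$ has a primitive $\psi_0$ on $J$, bounded by $C$ times the maximum of $|c|$ on this face. Put
\[
\psi=\psi_0-\int_t^1\varphi''(\cdot,t')\,dt' .
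\]
Then $d\psi=\varphi$ in the interior of $P$. In case i), $r^\mu$ is nondecreasing in $t$, so the Cauchy--Schwarz inequality gives $\int|\psi|^2r^\mu\le C|c|_\mu^2$. In case ii), $|\varphi|\le Cr^{-l}\sup|c|$, and so $|\psi|\le Cr^{1-l}\sup|c|$.

In case iii) we integrate from the bottom. We first check that
\begin{equation}\label{trace}
\int_P\frac{|\varphi'|^2}{t}\le C\int_P\frac{|\varphi|^2}{r}<\infty ,
\end{equation}
by considering each top simplex. If the simplex misses $\{t=0\}$, then $t\ge r/C$ on it. If it has a facet in $\{t=0\}$, then $\varphi'$ is affine and vanishes on that facet. If it meets $\{t=0\}$ in a smaller face, then its slice at height $t$ has measure at most $Ctr_\sigma^{m-1}$. The inequality follows in each case.

By \eqref{trace}, there are $t_j\to0$ with $\varphi'(\cdot,t_j)\to0$ in $L^2(J)$. For $l=0$ this forces the constant $c$ to vanish. For $l\ge1$, the form $1_{t>t_j}\int_{t_j}^t\varphi''$ has differential $1_{t>t_j}(\varphi-\varphi'(\cdot,t_j))$. In the limit, $\psi=\int_0^t\varphi''$ satisfies $d\psi=\varphi$ in the interior of $J\times[-1,1]$, where both forms are extended by zero to $t<0$. Since $\mu<1$, Hardy's inequality in the variable $t+s(u)$ gives
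\[
\int|\psi|^2r^{\mu-2}\le C\int|\varphi|^2r^\mu .
\]

It remains to turn $\psi$ into a cochain. For each vertex $v$ choose a ball of radius $r_v/C$, within distance $r_v/20$ of $v$, in the interior of $P$. In case iii), for $v\in T_0$, place the ball in the interior of $J\times[-1,0]$ instead. Move the vertices independently to uniformly distributed points of these balls, and let $\tilde\sigma$ be the affine simplex obtained from $\sigma$.

Define $(R\psi)_\sigma$ to be the mean of $\int_{\tilde\sigma}\psi$. A point of $\tilde\sigma$ with given barycentric coordinates has probability density at most $Cr_\sigma^{-m-1}$, because one of the coordinates is at least $1/(m+2)$. So $R$ is defined on locally integrable forms, and $\cd R\psi=R\varphi$ by mollification.

Let $(H\varphi)_\sigma$ be the mean integral of $\varphi$ over the standard affine prism from $\tilde\sigma$ to $\sigma$. Stokes' theorem for piecewise polynomial forms gives $c-R\varphi=\cd H\varphi$. Thus $\gamma=R\psi+H\varphi$ satisfies $\cd\gamma=c$, and
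\[
|\gamma_\sigma|\le Cr_\sigma^{l-m-2}\int_{N_\sigma}|\psi|+Cr_\sigma^{l}\sup_{N_\sigma}|\varphi| ,
\]
where $N_\sigma$ is the $r_\sigma/10$-neighbourhood of $\sigma$ in the domain of the forms. The sets $N_\sigma$ have bounded overlap, so the three estimates follow from those for $\psi$. In case iii), the simplex $\tilde\sigma$ and the prism lie in $\{t\le0\}$ when $\sigma\in T_0$. Hence $\gamma$ vanishes on $T_0$.
\end{proof}

\section{Inductive analysis of the de Rham complex}

\subsection{The Poincar\'e lemma near $K$}
Fix the shell
\[
A^\circ=\{|u|<1/8,\ 1/16<|z|<1/4\}\subset B(o,1/3).
\]

\begin{proposition}\label{main}
There are $\eps,\delta,L,C>0$ with the following property. Let $(X,x)$ be $\delta$-conical, and let $\theta$ be an $\eps$-chart of scale $1$ at $x$. Then $\theta(A^\circ)$ consists of good points. With classes in $E$ taken on this set:
\begin{itemize}
\item[1)] If $k\le f/2$, each $\alpha\in E^k$ is the class of a closed form on $B(x,1/2)$ of norm at most $C|\alpha|$.
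\item[2)] A closed $L^2$ form $\omega$ of degree $k$ on $B(x,L)$ satisfies $|[\omega]|\le C\|\omega\|$. If $k>f/2$ or $[\omega]=0$, then $\omega=d\beta$ on $B(x,1/2)$ with $\|\beta\|\le C\|\omega\|$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix a small $\eps$, apply Proposition \ref{neck}, and form $P$ and $T$.

\emph{Step 1: the double complex.} Put $\theta_\sigma=\theta_{u_\sigma,r_\sigma}$. For each \emph{stage} $j=0,\dots,2n+2$, put $\lambda=2^{-4-j-\dim\sigma}\lambda_0\ge4$ and
\[
U_\sigma=\theta_\sigma(B_\lambda)\ \text{ if }\sigma\in T_0,\qquad
U_\sigma=\theta_\sigma(A_\lambda)\ \text{ if }\sigma\notin T_0 .
\]
By a) and b) of Proposition \ref{neck}, $U_\sigma\subset U_{\sigma'}$ when $\sigma'$ is a face of $\sigma$. Using the chart $\theta_{0,2}$, we see that all these sets lie in $B(x,L)$ with $L=10\lambda_0$.

The sets have bounded overlap. Indeed, if $y\in U_\sigma$, then $|u_\sigma-\pi(y)|\le Cr_\sigma$ and $t_\sigma\le r_\sigma$. Moreover $r_\sigma$ is comparable to $s(\pi(y))$ if $\sigma\in T_0$, and to $h(y)$ otherwise.

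By c), Lemma \ref{local} applies to every $U_\sigma$. Each use of part ii) of that lemma advances the stage by one, and we shall not record this in the notation. By \eqref{transition}, the restrictions from a face to a simplex act on classes by elements of $\Gamma$. They define a local system on the contractible set $P$. We may therefore change the identifications with $E$ by elements of $\Gamma$ so that all these restrictions act as the identity. For an element $\xi$ of the double complex, put
\[
\|\xi\|^2=\sum_\sigma r_\sigma^{-2\dim\sigma}\|\xi_\sigma\|^2 .
\]

Let $Z=\{h=0,\ s\circ\pi=0\}$ and $W=B(x,1/2)\setminus Z$. The map
\[
F=\big(\pi,\ (h-s\circ\pi)_+\big):W\to P
\]
is uniformly Lipschitz, and $r\circ F=\max(h,s\circ\pi)$. It follows from a) and b) that the preimage of the open star of $\sigma$ has closure in $U_\sigma$. For $\sigma\notin T_0$ this uses that the open star lies in $\{t>0\}$, where $r\circ F=h$.

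Let $b_v$ be the barycentric coordinates of $T$. Normalize the functions $(b_v\circ F-\frac1{2m+4})_+$ to get a partition of unity $(\chi_v)$ on $W$. The forms \eqref{whitney} then satisfy $|w_\sigma|\le Cr_\sigma^{-\dim\sigma}$, so
\begin{equation}\label{collate}
\|\cI\xi\|\le C\|\xi\| .
\end{equation}

The set $Z$ is removable. By a) and b), $Z\cap B(x,1/2)$ is covered by $Ct^{-m}$ balls of radius $t$, for every $t\le1$. Its $t$-neighbourhood therefore has volume at most $Ct^{n-m}\le Ct^2$. So there are Lipschitz cutoffs vanishing near $Z$ whose differentials are bounded in $L^2$ and supported on sets of measure tending to zero. Inserting them in the definition of $d$ shows that an equation $d\beta=\omega$ between $L^2$ forms on $W$ holds on $B(x,1/2)$.

Finally, choose a vertex $v_*$ of a simplex containing $(0,1/8)$. The transition between $\theta_{v_*}$ and $\theta$ is close to a similarity, and $\theta(A^\circ)\subset\theta_{v_*}(A_4)$. So $\theta(A^\circ)$ consists of good points. For a small $\kappa=\kappa(n)$ and $\eps\ll\kappa$, the image under $\theta_{v_*}$ of the shell
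\[
A'=\{|u|<\kappa,\ 1-\kappa<|z|<1+\kappa\}
\]
lies in $\theta(A^\circ)$, and $\chi_{v_*}=1$ there. By \eqref{transition}, we may normalize the identifications so that classes on $\theta(A^\circ)$ agree with classes at $v_*$.

\emph{Step 2: classes of degree $a\le f/2$.} Given $\alpha\in E^a$, we construct a $\DD$-cocycle $e(\alpha)=e^0+\dots+e^a$, where $e^l$ has level $l$ and form degree $a-l$, such that
\begin{equation}\label{ebound}
[e^0_v]=\alpha,\qquad\|e^l_\sigma\|\le Cr_\sigma^{n/2-a+l}|\alpha| .
\end{equation}
Choose $e^0$ by Lemma \ref{local} iii). The forms $(\cd e^0)_\sigma$ have class zero, so part ii) gives $e^1$ with $de^1=\cd e^0$.

Suppose that $l\ge1$ and $\DD(e^0+\dots+e^l)=\cd e^l$. The forms $(\cd e^l)_\sigma$ are closed. By Lemma \ref{local} i), their classes form a cocycle bounded by $C|\alpha|$, of degree $l+1\ge2$. By Lemma \ref{hardy} ii), this cocycle is $\cd\gamma$ with $|\gamma|\le C|\alpha|$. Subtract from each $e^l_\sigma$ a closed representative of $\gamma_\sigma$, given by Lemma \ref{local} iii). This preserves \eqref{ebound}, and now $\cd e^l$ has class zero. So Lemma \ref{local} ii) gives $e^{l+1}$. When $l=a$, it gives $\cd e^a=0$ instead, and the construction ends.

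The form $\cI e(\alpha)$ is closed, and by \eqref{collate} and \eqref{ebound}
\[
\|\cI e(\alpha)\|^2\le C|\alpha|^2\sum_\sigma r_\sigma^{n-2a}\le C|\alpha|^2\int_Pr^{f-2a}\le C|\alpha|^2 .
\]
It equals $e^0_{v_*}$ on $\theta_{v_*}(A')$, so its class is $\alpha$. This proves 1).

Fix these cocycles for a bas $(\alpha_i)$ of $E^a$. For an $E^a$-valued cochain $\gamma=\sum\gamma_i\alpha_i$, put $\gamma\cup e=\sum\gamma_i\cup e(\alpha_i)$, using the Alexander--Whitney product. Since $n-2a=(f-2a)+m+1$, the bound \eqref{ebound} gives
\begin{equation}\label{cup}
\DD(\gamma\cup e)=\cd\gamma\cup e,\qquad\|\gamma\cup e\|\le C|\gamma|_{f-2a}.
\end{equation}

\emph{Step 3: primitives.} Let $\omega$ be as in 2). The bound on $[\omega]$ is Lemma \ref{local} i) at $v_*$. Assume that $k>f/2$ or $[\omega]=0$. The restrictions of $\omega$ form a $\DD$-cocycle $\xi_0$ of level zero. By bounded overlap, $\|\xi_0\|\le C\|\omega\|$. We remove its components in order of decreasing form degree.

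Suppose we have reached a cocycle $\xi$ with $\|\xi\|\le C\|\omega\|$, all of whose components have form degree at most $a$. The component of degree $a$ has level $l=k-a$ and consists of closed forms. Their classes form an $E^a$-valued $l$-cocycle $c$. By Lemma \ref{local} i),
\[
|c|_\mu\le C\|\xi\|,\qquad\mu=f-2a ,
\]
and $c$ vanishes on $T_0$ if $a>f/2$. We claim that there is $g$ with $\|g\|+\|\DD g\|\le C\|\xi\|$ such that $\DD g$ has form degree at most $a$ and its component of degree $a$ has class $c$. There are three cases.
\begin{itemize}
\item Let $l=0$. Then $c$ is constant. It vanishes by hypothesis if $k\le f/2$, and by Lemma \ref{hardy} iii) otherwise. Take $g=0$.
\item Let $l\ge1$ and $a\le f/2$. Write $c=\cd\gamma$ by Lemma \ref{hardy} i), and take $g=\gamma\cup e$. The claim follows from \eqref{cup}.
\item Let $l\ge1$ and $a>f/2$, so that $\mu\le-1$. Write $c=\cd\gamma$ by Lemma \ref{hardy} iii). Let $g_\sigma=0$ on $T_0$, and elsewhere let $g_\sigma$ be the representative of $\gamma_\sigma$ given by Lemma \ref{local} iii). Then $\DD g=\cd g$, and
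\[
\|g\|^2+\|\cd g\|^2\le C\sum_{\dim\sigma=l-1}r_\sigma^{n-2a-2l}|\gamma_\sigma|^2=C|\gamma|^2_{\mu-2}\le C\|\xi\|^2 .
\]
\end{itemize}

Let $\xi'$ be the component of degree $a$ of $\xi-\DD g$. Its classes vanish. Lemma \ref{local} ii) gives $\zeta$ with $(-1)^ld\zeta=\xi'$ and $\|\zeta_\sigma\|\le Cr_\sigma\|\xi'_\sigma\|$. The factor $r_\sigma$ shows that $\|\zeta\|+\|\DD\zeta\|\le C\|\xi\|$. The cocycle $\xi-\DD(g+\zeta)$ has form degree at most $a-1$.

After $k+1$ steps we have $\xi_0=\DD\zeta_0$ with $\|\zeta_0\|\le C\|\omega\|$. Steps 2 and 3 together use at most $2n+2$ stages. By \eqref{collate} and the removability of $Z$, the form $\beta=\cI\zeta_0$ proves 2).
\end{proof}

\subsection{End of induction}

\begin{proof}[Proof of Theorem \ref{allgood}]
Take the constants of Proposition \ref{main}. Decrease $\delta$ so that every $\delta$-conical space has an $\eps/2$-chart of scale $1$ at its base point. By Lemma \ref{dichotomy}, there is $\delta'>0$ such that if $(X,x)$ is $\delta'$-conical, then either $x$ is good, or $x$ is $\delta$-conical at every scale $r\le1$. In the second case call $x$ \emph{residual}. We show that residual points satisfy (G1) and (G2).

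Let $x$ be residual, and choose $\eps/2$-charts $\theta_r$ of scale $r$ at $x$. Put $B=B(o,1/3)$ and $B'=B(o,1/24)$. Then
\[
\theta_r(B)\supset\theta_{r/4}(B)\supset\theta_r(B')\supset\theta_{r/4}(B').
\]
By (I2), any two consecutive restriction maps on $\IH^*$ have bijective composite, so all three are bijective. Passing to the limit, $\IH^*(\theta_rB)\cong\IH^*_x$. Thus $\IH^k_x=0$ for $k>f/2$, and for $k\le f/2$ there are isomorphisms
\begin{equation}\label{stalk}
\IH^k_x\xleftarrow{\ \cong\ }\IH^k(\theta_rB)\xrightarrow{\ \cong\ }\IH^k(\theta_rA^\circ)=E^k .
\end{equation}

Any finite set of germs at $x$ is defined on some ball $B(x,Lr)$. So Proposition \ref{main} 2), applied to $r^{-1}X$, gives $\dim H^k(\Omega_X)_x\le\dim\IH^k_x$. This inequality also holds at good points. It therefore holds on the whole open set of $\delta'$-conical points of $X$, and Lemma \ref{canonical} provides the canonical morphism there. At a residual point this morphism is onto on stalks, by Proposition \ref{main} 1) and \eqref{stalk}. Comparing dimensions, it is bijective. This proves (G1).

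Now let $(\phi_i)$ be as in (G2), with $x$ residual, and put $x_i=\phi_i(x)$. Fix a small $r$, with $r^2\le\delta$. For large $i$, the space $(r^{-1}X_i,x_i)$ is $\delta$-conical, and $\phi_i\theta_r$ restricts to an $\eps$-chart. So Proposition \ref{main} applies with constants independent of $i$. By \eqref{stalk}, the classes appearing in it are those appearing in (G2).

A germ of a closed section of $\cB$ at $x$ is a sequence bounded on $B(x_i,Lr)$, for small $r$. By 2), its classes are bounded, and if they vanish it has bounded primitives on $B(x_i,r/2)$. By 1), every bounded sequence of classes occurs. The finitely many excluded indices are handled by (G1) for $X_i$, after shrinking the neighbourhood of $x$. This proves (G2).

Thus every $\delta'$-conical space satisfies (G1) and (G2). For $r=\sqrt{\delta'}$, the space $(r^{-1}X,x)$ is $\delta'$-conical for all $(X,x)$ in a neighbourhood of $(K,o)$ in $\cM$. Hence $(K,o)\in\cG$, contrary to its choice.
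\end{proof}

\section{The Hodge Laplacian on Alexandrov spaces}

Let $\mathcal A$ be the class of spaces in Theorem \ref{B}. It is compact for Gromov--Hausdorff convergence. After rescaling, every space in Theorem \ref{A} belongs to such a class. In this section constants depend only on $n$, $D$ and $v_0$.

\begin{proposition}\label{gap}
For $X\in\mathcal A$ we have $H^*_{(2)}(X)\cong\IH^*(X)$. Every exact $L^2$ form $\omega$ has a primitive $\beta$ with $\|\beta\|\le C\|\omega\|$.
\end{proposition}

\begin{proof}
By Theorem \ref{allgood} and Lemma \ref{canonical}, $\Omega_X\cong\IC$. Since $\Omega_X$ is soft, the first assertion follows. If the second failed, there would be $X_i\to X$ in $\mathcal A$ and exact forms $\omega_i$ of norm one whose primitives all have norm at least $i$. This contradicts Lemma \ref{sequence} with $Q=X$.
\end{proof}

\begin{lemma}\label{codim}
There are $N,C$ with the following property, for all $X\in\mathcal A$, $y\in X$ and $r\le1$. The closed $L^2$ forms on $B(y,2r)$ have a subspace of codimension at most $N$ whose elements satisfy $\omega=d\beta$ on $B(y,r)$, with $\|\beta\|\le Cr\|\omega\|$.
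\end{lemma}

\begin{proof}
Suppose that this fails for $(X_i,y_i,r_i)$ with $N=C=i$. After rescaling and passing to a subsequence, the spaces converge in $\cM$ to some $(Y,y)$. Put $Q=\overline B(y,5/4)$. By (I1), the map $\IH^*(B(y,3/2))\to\IH^*(Q)$ has finite rank. So the closed forms whose class vanishes on $\phi_i(Q)$ have bounded codimension. By Lemma \ref{sequence}, every bounded sequence of such forms has bounded primitives on the unit balls. This is a contradiction.
\end{proof}

Choosing the primitive of least norm makes $\beta$ linear in $\omega$.

\begin{proposition}\label{count}
For $X\in\mathcal A$ and $\lambda\ge0$, the spectral projection of $\Delta$ for $[0,\lambda]$ has rank at most $C(1+\lambda)^{n/2}$.
\end{proposition}

\begin{proof}
Let $r\le8^{-n-2}$. Take a maximal $r$-separated set, the cover by balls of radius $2r$ about its points, and a subordinate $C/r$-Lipschitz partition of unity. By the Bishop--Gromov inequality, the nerve has bounded valence and at most $Cr^{-n}$ simplices. To an $l$-simplex with $l\le n$, attach the ball of radius $8^{n+2-l}r$ about its first vertex.

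Given a closed $k$-form $\omega$, let $\xi^0$ be the family of its restrictions to the balls of level zero. Successively solve $(-1)^ld\zeta^l=\xi^l$ on the balls of half the radius, using Lemma \ref{codim}, and put $\xi^{l+1}=-\cd\zeta^l$. The forms $\xi^{l+1}$ are closed. At $l=k$ the equation reads $\xi^k=0$.

Each step imposes at most $N$ linear conditions on $\omega$ for each simplex, and gains a factor $Cr$. When all the conditions hold, $\DD\sum\zeta^l=\xi^0$. Since $|w_\sigma|\le Cr^{-l}$, the form $\beta=\cI\sum\zeta^l$ satisfies
\[
d\beta=\omega,\qquad\|\beta\|\le C_1r\|\omega\| .
\]
These $\omega$ form a subspace of codimension at most $Cr^{-n}$ in $\ker d$. If such an $\omega$ is in the domain of $d^*$, then
\[
\|\omega\|^2=\langle\beta,d^*\omega\rangle\le C_1r\|\omega\|\,\|d^*\omega\| .
\]
Hence the spectral subspace of $\Delta|_{\ker d}$ for $[0,(2C_1r)^{-2}]$ has dimension at most $Cr^{-n}$. Finally, the polar decomposition of $d$ identifies $\Delta_k$ on $(\ker d)^\perp$ with $\Delta_{k+1}$ on the closure of the image of $d$.
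\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
By Proposition \ref{count}, the resolvent is compact. So $d$ has closed range and $\ker\Delta_k\cong H^k_{(2)}(X)$. With Proposition \ref{gap}, this proves Theorem \ref{A}.

Proposition \ref{gap} also gives $\lambda_{k,1}\ge C^{-1}$. Proposition \ref{count} then gives $j\le C\lambda_{k,j}^{n/2}$, which is the lower bound in Theorem \ref{B}.

The upper bound is a test form argument, as in \cite{Lo2}. By (A1), (A2) and the compactness of $\mathcal A$, each $X^*$ contains an open set which is $C$-bi-Lipschitz to the unit cube. Let $k\ge1$, and fix a smooth compactly supported $(k-1)$-form on the cube which is not closed. Place rescaled copies of it in $j$ disjoint subcubes of side $t\ge j^{-1/n}/2$. Let $V$ be the span of their differentials.

If $\omega\in V$ and $\omega=d\beta$, then Euclidean integration by parts gives $\|\omega\|^2\le Ct^{-1}\|\beta\|\|\omega\|$. On exact forms, $\langle\Delta^{-1}\omega,\omega\rangle$ is the least squared norm of a primitive. It is therefore at least $C^{-1}t^2\|\omega\|^2$ on the $j$-dimensional space $V$. The min--max principle gives $\lambda_{k,j}\le Cj^{2/n}$. For $k=0$, use that the positive eigenvalues on functions are those on exact one-forms.
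\end{proof}

\section{Epilogue}

For a compact Alexandrov space without boundary, the Hodge package takes the following form.
\begin{enumerate}
\item The Laplacian has compact resolvent in every degree. \emph{Proposition \ref{count}.}
\item Its kernel is upper middle perversity intersection cohomology, and the $L^2$ complex agrees with Deligne's complex already at the level of sheaves. \emph{Theorem \ref{allgood} and Proposition \ref{gap}.}
\item The $j$th positive eigenvalue is comparable to $j^{2/n}$. \emph{Theorem \ref{B}.}
\item The constants depend only on the dimension and on the bounds for curvature, diameter and volume. On a Riemannian manifold, $X^*=X$ and $\Delta$ is the usual Hodge Laplacian. \emph{Corollary \ref{C} is therefore the case $j=1$ of Theorem \ref{B}.}
\end{enumerate}

\end{document}
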